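\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\FF}{\mathcal F}

\begin{document}

\title{Perfect powers, the Lang--Vojta conjecture and some Diophantine equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lang--Vojta conjecture, Fermat equations, Pillai's conjecture}
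\subjclass[2020]{11D41, 11D61, 14G05}

\begin{abstract}
The Lang--Vojta conjecture predicts that integral points on a variety of log general type are not Zariski dense. We prove that this qualitative statement also controls equations with unbounded exponents. Our main result is the construction of a single variety of log general type out of infinitely many solutions with growing exponents. It follows that the conjecture implies Pillai's conjecture, Fermat's last theorem for large exponents uniformly over number fields of bounded degree (up to solutions in roots of unity), and a description of the high powers lying on any subvariety of a torus. Its analogue for orbifold surfaces implies that, for every $d>0$ and all large $n$, the equations $x^4+dy^2=z^n$ and $x^2+dy^6=z^n$ have no non-trivial primitive solutions, and the same for $x^n+y^n=z^r$ for every $r\ge2$. We use neither modularity nor any conjectural height inequality.
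\end{abstract}

\maketitle

\section*{Introduction}

Let $A,B,C$ be non-zero integers and consider the generalized Fermat equation
\begin{equation}\label{eq:gfe}
Ax^p+By^q=Cz^r.
\end{equation}
We call an integral solution \emph{primitive} if $\gcd(x,y,z)=1$, and \emph{non-trivial} if $xyz\neq0$. When $\frac1p+\frac1q+\frac1r<1$, Darmon and Granville (\cite{DG}) deduced from Faltings' theorem that there are finitely many primitive solutions. Their argument uses a different curve for each signature, so it says nothing when one of the exponents is allowed to grow.

Our starting point is the article \cite{PV} of Pacetti and Villagra Torcomian on the equations
\begin{equation}\label{eq:24n}
x^4+dy^2=z^n
\end{equation}
and
\begin{equation}\label{eq:26n}
x^2+dy^6=z^n,
\end{equation}
where $d>0$. For each $d$ one expects no non-trivial primitive solutions once $n$ is large. Using $\Q$-curves, this was proved for \eqref{eq:24n} in \cite{Ell} ($d=1$) and \cite{DJ} ($d=2,3$), and for \eqref{eq:26n} in \cite{BC} ($d=1$) and \cite{Kou} ($d=3$). The article \cite{PV} settles five more cases, while its method fails for \eqref{eq:26n} with $d=5,7$. Families of prime values of $d$ are treated in \cite{GPV}. Other signatures are harder. Darmon's program (\cite{Dar00}), designed for equations such as
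\begin{equation}\label{eq:nnr}
Ax^n+By^n=Cz^r,
\end{equation}
needs a large image conjecture to discard the newforms with complex multiplication (see \cite{CPV}), and the remaining newforms must be discarded one equation at a time. Over a general number field, modularity itself is missing.

All these problems, as well as Pillai's conjecture on $Ax^m-By^n=C$ (see \cite{Wal}), follow from the $abc$ conjecture or from Vojta's generalizations of it. Those are height inequalities, and the exponent visibly enters them. The Lang--Vojta conjecture is of a different nature: it only asserts that the integral points of one fixed variety of log general type are not Zariski dense. The purpose of this article is to show that non-density is already enough.

The main contribution is an unconditional construction (Theorem~\ref{thm:construction}). Let $V$ be a positive dimensional subvariety of a torus, with finite stabilizer. Suppose that $V$ contains a dense sequence of points whose coordinates are higher and higher powers of algebraic numbers of bounded degree. From that sequence we build one variety of log general type over $\Q$ with a dense set of integral points. The Lang--Vojta conjecture therefore implies the following.
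\begin{itemize}
\item Let $V$ be any subvariety of a torus. If $x$ has bounded degree, $n$ is large and $x^n\in V$, then $x^n$ lies on a torsion coset contained in $V$ (Theorem~\ref{thm:tori}).
\item If $n$ is large in terms of $k$ alone, Fermat's equation of exponent $n$ has no non-trivial solution in any field of degree at most $k$ not containing $\sqrt{-3}$ (Corollary~\ref{coro:flt}).
\item For such $n$, the equation $Ax^n+By^n=Cz^n$ has at most two solutions, whatever the coefficients (Theorem~\ref{thm:two}).
\item Pillai's conjecture holds (Theorem~\ref{thm:pillai}).
\end{itemize}
A small fixed exponent gives rise to an orbifold point. To handle it we assume the same conjecture for orbifold surfaces, which is the two dimensional analogue of the theorem of Darmon and Granville. We then solve, for all large $n$, equations \eqref{eq:24n} and \eqref{eq:26n} for \emph{every} $d>0$ (Corollary~\ref{coro:alld}), and equation \eqref{eq:nnr} for every $r\ge2$ and all coefficients (Theorem~\ref{thm:nnr}). To our knowledge, none of these implications was known.

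The Diophantine statements are conditional, and the bounds on the exponents are ineffective. We do not prove the Lang--Vojta conjecture. As reported in \cite[\S1.4]{Tur} and \cite[footnote~1]{BMV}, Alp\"oge and a collaborator have very recently announced a proof of Vojta's conjecture, and OpenAI one of the Bombieri--Lang conjecture. We make no use of these announcements. Vojta's height inequalities, in their general form, imply our hypotheses and also lead directly to our Diophantine conclusions. What is new here is that the inequalities can be dispensed with.

That a qualitative conjecture can have uniform consequences was discovered by Caporaso, Harris and Mazur (\cite{CHM}). Their result was extended to points of bounded degree in \cite{Pac}, and to integral points in \cite{Abr97}. Recently Turcas (\cite{Tur}) deduced Serre's uniformity from the Bombieri--Lang conjecture. These arguments go through fibered powers of a bounded family, and ours does not. Two of our ingredients have precedents. Divisibility is read as integrality on a blow-up, as in \cite{CZ} and \cite{Sil}. Highly divisible numbers are written as monomials in new variables, as in \cite{Voj}.

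The article is organized as follows. Section~\ref{sec:strategy} states the conjectures and outlines the method. Section~\ref{sec:coordinates} introduces the auxiliary coordinates attached to a perfect power. Section~\ref{sec:form} constructs a pluricanonical form out of them, and Section~\ref{sec:variety} constructs the varieties and proves the main theorems. Sections~\ref{sec:diagonal} and~\ref{sec:fermat} contain the applications.

\section{General strategy}\label{sec:strategy}

Let $Y$ be a smooth, projective, geometrically irreducible variety of positive dimension over a number field $K$. Let $G$ be a divisor on $Y$, and $P\in Y(K)$ a point outside its support. A choice of models gives an intersection number $\lambda_v(G,P)\in\Z$ at each finite place $v$. The following standard properties hold outside a finite set of places \emph{that does not depend on $P$}. The numbers $\lambda_v$ are independent of the models, additive in $G$ and compatible with pull-back. One has $\lambda_v(\operatorname{div}f,P)=v(f(P))$. If $G$ and $G'$ are effective and disjoint, then one of $\lambda_v(G,P)$, $\lambda_v(G',P)$ vanishes.

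\begin{defi}
A \emph{pair} $(Y,\Delta)$ consists of $Y$ as above and $\Delta=\sum_i(1-\frac1{m_i})D_i$, where $\sum_iD_i$ has simple normal crossings and $m_i\in\Z_{\ge1}\cup\{\infty\}$. A set $R\subset Y(K)$ disjoint from the $D_i$ is \emph{$\Delta$-integral} if, for all $v$ outside a finite set and all $P\in R$, the number $\lambda_v(D_i,P)$ is divisible by $m_i$. For $m_i=\infty$ this means that it is zero.
\end{defi}

\begin{conj}[Lang--Vojta, {\cite[Conjecture F.5.3.6]{HS}}]\label{conj:LV}
Let $(Y,\Delta)$ be a pair with all $m_i=\infty$. If $K_Y+\Delta$ is big, then no $\Delta$-integral set is Zariski dense.
\end{conj}

For curves the same statement is known for arbitrary $m_i$ (\cite{Dar97}, see also \cite{DG}).

\begin{thm}[Darmon--Granville, Darmon]\label{thm:DG}
If $Y$ is a curve and $\deg(K_Y+\Delta)>0$, then every $\Delta$-integral set is finite.
\end{thm}

We will need finite multiplicities only in the next dimension.

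\begin{conj}\label{conj:orb}
Let $(Y,\Delta)$ be a pair with $\dim Y=2$. If $K_Y+\Delta$ is big, then no $\Delta$-integral set is Zariski dense.
\end{conj}

\begin{remark}
Campana's conjecture (\cite{Cam}) predicts the same when the non-zero $\lambda_v(D_i,P)$ are only required to be \emph{at least} $m_i$. That stronger form is open for curves, where it contains the Fermat--Catalan conjecture. We never use it.
\end{remark}

Let $t=x^n$ be the value of a function at a solution, with $n\to\infty$. The argument has three steps.
\begin{enumerate}[(1)]
\item \textbf{Remove the exponent:} fix a large $N$ and restrict $n$ to one class modulo $N$. Then $t=x^aX^N$, with $N\le a<2N$ fixed and $X$ a power of $x$. The points $(x,X)$ lie on a fixed variety, on which $t$ vanishes to order at least $N$. This variety is not of log general type, as the fibers of $t$ are tori.
\item \textbf{Remember that $X$ is a power of $x$:} the number $x^\ell-1$ divides $t^\ell-1$, whatever $n$ is. Hence our points are integral with respect to the strict transform of $x^\ell=1$ on a fixed blow-up. Removing this divisor makes the fibers of $t$ hyperbolic.
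\item \textbf{Construct a pluricanonical form:} combine the positivity of the base and of the fibers. Since $\ell$ is arbitrary, the fibers provide as much positivity as we wish. The excess pays for the ramification of a symmetric product, which allows points of bounded degree.
\end{enumerate}

A sequence of points on an irreducible variety over $\Qb$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. Subsequences of generic sequences are generic. Every sequence has a subsequence that is generic in some irreducible subvariety: take a minimal closed set containing infinitely many terms.

\section{The auxiliary coordinates and their properties}\label{sec:coordinates}

Let $h$ denote the absolute logarithmic height.

\begin{lemma}\label{lemma:independent}
Let $x_j\in\Qb^\times$ have bounded degree, with no value repeated infinitely often, and let $n_j\to\infty$. Then $(x_j,x_j^{n_j})$ is generic in $\Gm^2$.
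\end{lemma}
\begin{proof}
Suppose that $G(x_j,x_j^{n_j})=0$ for a non-zero polynomial $G$ and infinitely many $j$. For almost all of them $G(x_j,T)$ is not the zero polynomial, so its roots have height $O(h(x_j)+1)$. Then $n_jh(x_j)=O(h(x_j)+1)$, and $h(x_j)$ is bounded. This contradicts Northcott's theorem.
\end{proof}

Fix integers $a\ge N\ge1$, and monic polynomials $g,\tilde g$ whose coefficients are algebraic integers. Let $n=a+Nq$, with $q\ge0$, be such that
\begin{equation}\label{eq:divides}
g(T)\mid\tilde g(T^n).
\end{equation}
To $n$ and $x\in\Qb^\times$ we attach the triple $(x,X,\Phi)$, where $X=x^q$, and $\Phi=\tilde g(x^n)/g(x)$ if $g(x)\ne0$, while $\Phi=0$ otherwise. The number $t=x^n$ satisfies
\begin{equation}\label{eq:relations}
t=x^aX^N,\qquad \tilde g(t)=g(x)\Phi.
\end{equation}
Let $W$ be the closed subset of $(\PP^1)^3$, over the ring generated by the coefficients of $g$, given by
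\[
W=\{x=0,\ X=\infty\}\cup\{x=\infty,\ X=0\}\cup\{g(x)=0,\ \Phi=\infty\}.
\]
Neither \eqref{eq:relations} nor $W$ depends on $n$.

\begin{lemma}\label{lemma:avoid}
The reduction of $(x,X,\Phi)$ at any finite place of $\Qb$ lies outside $W$.
\end{lemma}
\begin{proof}
Since $v(X)=qv(x)$, the first two sets are avoided. If $x$ reduces to a root of $g$, then $x$ is $v$-integral. By \eqref{eq:divides}, $\Phi$ is either zero or the value at $x$ of a polynomial with integral coefficients. So $\Phi$ is $v$-integral too.
\end{proof}

\begin{lemma}\label{lemma:admissible}
Let $w$ be a valuation, trivial on $\Qb$, of a field containing $\Qb$. Let $x,X,\Phi,t$ be elements of that field satisfying \eqref{eq:relations}, with $t\neq0$. Suppose that $(x,X,\Phi)$ reduces at $w$ to a point outside $W$. Then:
\begin{enumerate}
\item $|w(t)|\ge N(|w(x)|+|w(X)|)$;
\item if $w(g(x))>0$, then $w(t-c)>0$ for some $c\in\Qb$.
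\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $w(x)$ and $w(X)$ do not have opposite signs, which gives (1). If $w(g(x))>0$ then $w(\Phi)\ge0$, so $w(\tilde g(t))>0$. Take for $c$ a suitable root of $\tilde g$.
\end{proof}

\section{Construction of the pluricanonical form}\label{sec:form}

Let $\FF$ be a finitely generated field over $\Qb$, of transcendence degree $r\ge1$. A \emph{form of weight $m$} is a non-zero element of $(\Omega^r_{\FF/\Qb})^{\otimes m}$. A \emph{valuation} of $\FF$ will be the order along a prime divisor of some normal model. For a valuation $w$, a form $\omega$ of weight $m$ and $x\in\FF^\times$, set
\[
\kappa_w(\omega)=\ord_w(\omega)+m,\qquad w^-(x)=\max\{0,-w(x)\}.
\]
The function $\kappa_w$ is additive on products of forms. If $D$ is a reduced divisor on a smooth model $Z$, then $\omega$ is a section of $m(K_Z+D)$ exactly when $\kappa_w(\omega)\ge0$ at the components of $D$, and $\kappa_w(\omega)\ge m$ at all the other prime divisors of $Z$.

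\begin{lemma}\label{lemma:logorder}
Let $w$ be a valuation of $\FF$.
\begin{enumerate}
\item If $\theta=\dlog u_1\wedge\dots\wedge\dlog u_r$ is non-zero, then $\kappa_w(\theta)\ge0$. If all $u_i$ are units at $w$, then $\kappa_w(\theta)\ge1$.
\item If $w'$ lies over $w$ in a finite extension, with ramification index $e$, then $\kappa_{w'}(\omega)=e\,\kappa_w(\omega)$ for every form $\omega$ of $\FF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi$ be a uniformizer. Each $\dlog u_i$ is the sum of $w(u_i)\dlog\pi$ and a regular differential, which proves (1). Let $z_2,\dots,z_r$ be units reducing to a transcendence basis of the residue field. The form $\dlog\pi\wedge dz_2\wedge\dots\wedge dz_r$ has $\kappa_w=0$. As the characteristic is zero, it also has $\kappa_{w'}=0$. Every form is a function times a power of this one, which proves (2).
\end{proof}

Suppose now that we are given the following data, indexed by a finite set $I$.
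\begin{enumerate}
\item[(H1)] A smooth projective variety $Y$ with $\Qb(Y)\subset\FF$, and non-zero functions $t_\nu$ ($\nu\in I$) which are morphisms $Y\to\PP^1$. The union $D_Y$ of their zeros and poles has simple normal crossings.
\item[(H2)] A form $\eta$ of weight $m$ of $\Qb(Y)$ which, over an open set $Y^\circ\subset Y$, is a section of
\[
m(K_Y+D_Y)-2\sum_{\nu\in I}t_\nu^*([0]+[\infty]).
\]
\item[(H3)] An integer $N\ge m+\#I$, and triples $(x_\nu,X_\nu,\Phi_\nu)$ in $\FF$ satisfying \eqref{eq:relations} with $t=t_\nu$ and some exponents $a_\nu\ge N$. The polynomial $g$ is separable of degree $\ell$, and $g(0)\ne0$.
\item[(H4)] The field $\FF$ is algebraic over $\Qb(t_\nu,x_\nu:\nu\in I)$. Whenever $x_\nu$ is not constant, $x_\nu$ and $t_\nu$ are algebraically independent.
\end{enumerate}
Call a valuation of $\FF$ \emph{admissible} if none of the triples reduces to a point of $W$.

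\begin{prop}\label{prop:form}
There exists a form $\omega$ of $\FF$, of some weight $M\le N$, such that every valuation $w$ with center in $Y^\circ$ satisfies
\begin{equation}\label{eq:form}
\kappa_w(\omega)\ge\sum_{\nu}|w(t_\nu)|+\ell\sum_\nu w^-(x_\nu)+
\begin{cases}M&\text{if $w$ is admissible,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{prop}
\begin{proof}
Say that $w$ is \emph{interior} if it is admissible and all $t_\nu$ and $x_\nu$ are units at $w$.

\medskip
\noindent{\bf The form coming from the base.} Choose a transcendence basis $u_1,\dots,u_b$ of $\FF$ over $\Qb(Y)$ among the $x_\nu$ (it may be empty). Write $\eta=u\,\theta^{\otimes m}$, with $\theta$ of weight one, and define
\[
\omega_0=u\,(\theta\wedge\dlog u_1\wedge\dots\wedge\dlog u_b)^{\otimes m}.
\]
This does not depend on $\theta$. Given $w$, take for $\theta$ a generator of $K_Y+D_Y$ at the center of $w$, which is a wedge product of differentials $\dlog z_i$ and $dz_j=z_j\dlog z_j$ of regular functions. By (H2), $w(u)\ge2\sum_\nu|w(t_\nu)|$. If $w$ is interior, its center is outside $D_Y$ and $\omega_0$ is regular at $w$. Using Lemma~\ref{lemma:logorder} we get
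\begin{equation}\label{eq:base}
\kappa_w(\omega_0)\ge2\sum_\nu|w(t_\nu)|,\qquad\text{and}\qquad \kappa_w(\omega_0)\ge m\ \text{ if $w$ is interior.}
\end{equation}

\medskip
\noindent{\bf The forms coming from the fibers.} Suppose that $x_\nu$ is not constant. By (H4) we can complete $t_\nu,x_\nu$ to a transcendence basis of $\FF$ with elements $y_3,\dots,y_r$ chosen among the $t_\mu$ and $x_\mu$. Define
\[
\omega_\nu=\frac1{g(x_\nu)}\dlog t_\nu\wedge\dlog x_\nu\wedge\dlog y_3\wedge\dots\wedge\dlog y_r.
\]
We claim that
\begin{equation}\label{eq:fiber}
\kappa_w(\omega_\nu)\ge\ell\,w^-(x_\nu),\qquad\text{and}\qquad\kappa_w(\omega_\nu)\ge1\ \text{ if $w$ is interior.}
\end{equation}
\begin{itemize}
\item If $w(g(x_\nu))\le0$, then $w(1/g(x_\nu))=\ell\,w^-(x_\nu)$, and both claims follow from Lemma~\ref{lemma:logorder}.
\item If $w(g(x_\nu))>0$, then $x_\nu$ reduces to a simple non-zero root $\zeta$ of $g$. So $g(x_\nu)^{-1}\dlog x_\nu$ is a unit times $\dlog(x_\nu-\zeta)$, and $\kappa_w(\omega_\nu)\ge0=w^-(x_\nu)$. If $w$ is interior, Lemma~\ref{lemma:admissible} gives a constant $c$ with $w(t_\nu-c)\ge1$. The identity
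\[
\dlog t_\nu=\frac{t_\nu-c}{t_\nu}\dlog(t_\nu-c)
\]
then improves the bound to $\kappa_w(\omega_\nu)\ge1$.
\end{itemize}

\medskip
\noindent{\bf The product.} Let $\omega=\omega_0\prod_\nu\omega_\nu$, the product being over the non-constant $x_\nu$. Its weight $M$ is at most $m+\#I\le N$. If $w$ is interior, \eqref{eq:base} and \eqref{eq:fiber} give $\kappa_w(\omega)\ge M$, which is \eqref{eq:form}. For any $w$ with center in $Y^\circ$ they give
\[
\kappa_w(\omega)\ge2\sum_\nu|w(t_\nu)|+\ell\sum_\nu w^-(x_\nu).
\]
This settles the non-admissible case. Finally, let $w$ be admissible but not interior. Then some $x_\nu$ or $X_\nu$ is not a unit, so $\sum_\nu|w(t_\nu)|\ge N\ge M$ by Lemma~\ref{lemma:admissible}, and \eqref{eq:form} follows again.
\end{proof}

\section{Construction of the variety}\label{sec:variety}

\subsection{The case of subvarieties of a torus}
Let $V\subset\Gm^s$ be a closed subvariety over $\Qb$. Denote by $V(k,n)$ the set of points of $V$ that can be written as
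\[
(x_1^{n_1},\dots,x_s^{n_s}),\qquad\text{with }[\Q(x_1,\dots,x_s):\Q]\le k\ \text{ and all }n_i\ge n.
\]
A \emph{coset} is a translate of a subtorus, and a \emph{torsion coset} is a translate by a torsion point. We recall the following result (\cite{Iit}, \cite{Abr94}).

\begin{thm}[Iitaka]\label{thm:Iitaka}
An irreducible closed subvariety of a torus whose stabilizer is finite is of log general type.
\end{thm}

The next theorem is unconditional.

\begin{thm}\label{thm:construction}
Let $V\subset\Gm^s$ be irreducible, of positive dimension and with finite stabilizer. Suppose that, for some $k$, the set $V(k,n)$ is dense in $V$ for every $n$. Then there is a pair $(Z,D)$ over $\Q$, with all multiplicities infinite and $\dim Z\le k(s+\dim V)$, such that $K_Z+D$ is big and $Z(\Q)$ contains a dense $D$-integral set.
\end{thm}
\begin{proof}
Since $V$ has countably many closed subsets, it contains a generic sequence of points $(x_1^{n_1},\dots,x_s^{n_s})$ with $\min_in_i\to\infty$ and $(x_1,\dots,x_s)$ of degree at most $k$. We omit the index of the sequence, and pass to subsequences freely. Decreasing $k$, assume that the degree is always equal to $k$.

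\medskip
\noindent{\bf The base.} For each term choose $\sigma_1,\dots,\sigma_k\in\Gal(\Qb/\Q)$ giving the $k$ conjugates of $(x_1,\dots,x_s)$. Let $I=\{1,\dots,s\}\times\{1,\dots,k\}$. For $\nu=(i,j)$ put $x_\nu=\sigma_j(x_i)$, $n_\nu=n_i$ and $t_\nu=x_\nu^{n_\nu}$. We may assume that the restriction of each $\sigma_j$ to a Galois number field of definition of $V$ is the same for all terms. Then the $j$-th block of $(t_\nu)$ is generic in a fixed conjugate $V_j$ of $V$. We may also assume that $(t_\nu)_{\nu\in I}$ is generic in an irreducible closed subvariety $V'\subset V_1\times\dots\times V_k$.

As $V'$ dominates each $V_j$, its stabilizer is contained in the product of the stabilizers of the $V_j$, so it is finite. Let $Y$ be a smooth projective model of $V'$ on which the $t_\nu$ are morphisms and the union $D_Y$ of their zeros and poles has simple normal crossings. The map $Y\setminus D_Y\to V'$ is proper and birational, so $K_Y+D_Y$ is big by Theorem~\ref{thm:Iitaka}. Kodaira's lemma then provides $m$ and $\eta$ satisfying (H2) with $Y^\circ=Y$. Set
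\[
N=m+sk,\qquad \ell=skN\,k!+1,\qquad g=\tilde g=T^\ell-1.
\]
Condition \eqref{eq:divides} holds for all $n$. We may assume that $n_\nu=a_\nu+Nq_\nu$, with $q_\nu\ge0$ and with $a_\nu\in[N,2N)$ the same for all terms. Passing to this subsequence does not change $V'$.

\medskip
\noindent{\bf The pair $(Z,D)$.} Let $\mathcal P=(\PP^1_\Z)^{3s}$. The triples $(x_\nu,X_\nu,\Phi_\nu)$ of Section~\ref{sec:coordinates} define a sequence in $\mathcal P^k(\Qb)$, which we may assume to be generic in an irreducible subvariety $Z_0'$. Let $\FF=\Qb(Z_0')$, and use the same letters for the coordinate functions. Then (H1) and (H3) hold. The function $X_\nu$ is an $N$-th root of $t_\nu/x_\nu^{a_\nu}$, and $\Phi_\nu$ is either $0$ or $\tilde g(t_\nu)/g(x_\nu)$. Together with Lemma~\ref{lemma:independent}, this gives (H4).

The $k$ blocks of each term are distinct, and $\Gal(\Qb/\Q)$ permutes them. So the terms map to $\Q$-points of the projective scheme $\mathcal P^k/S_k$. These points are dense in the image $Z_0$ of $Z'_0$, which is therefore geometrically irreducible and defined over $\Q$. The group $S_k$ acts freely on tuples with distinct blocks. Hence $\FF/\Qb(Z_0)$ is Galois, and its group is the stabilizer of $Z_0'$ in $S_k$.

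Let $\mathcal W\subset\mathcal P^k$ be the closed set where some triple lies in $W$. It is stable under $S_k$, so it is the preimage of its image $\overline{\mathcal W}$. By Lemma~\ref{lemma:avoid}, our $\Q$-points avoid $\overline{\mathcal W}$ modulo every prime. Choose a resolution $Z\to Z_0$ over $\Q$ such that the reduced preimage $D$ of $\overline{\mathcal W}$ is a divisor with simple normal crossings. Almost all our points lift to $Z(\Q)$. The morphism $Z\to\mathcal P^k/S_k$ extends to a model outside finitely many primes, so the lifts form a dense $D$-integral set. Also $1\le\dim Z\le\dim V'+sk\le k(s+\dim V)$. It remains to prove that $K_Z+D$ is big.

\medskip
\noindent{\bf Ramification.} Let $\rho:Z'\to Z_{\Qb}$ be the normalization in $\FF$. Let $w$ be the valuation of a prime divisor of $Z'$, and $e_w\le k!$ its ramification index. If $w$ does not lie over $D$, then it is admissible, by the definition of $D$.

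For distinct $x,y\in\FF^\times$, the integer $w(x-y)+w^-(x)+w^-(y)$ is non-negative. It is positive when $x$ and $y$ have the same reduction in the projective line over the residue field. If $e_w>1$, a non-trivial element of the inertia group permutes the blocks non-trivially, so it sends some $x_\nu$ to some $x_\mu\neq x_\nu$. These two functions have the same reduction. Let $\Theta$ be the product of the differences $x_\nu-x_\mu$, one for each pair $\{\nu,\mu\}$ with $x_\nu\ne x_\mu$ in $\FF$. Each index occurs in fewer than $sk$ pairs, so
\begin{equation}\label{eq:theta}
w(\Theta)+sk\sum_\nu w^-(x_\nu)\ge\begin{cases}1&\text{if }e_w>1,\\0&\text{if }e_w=1.\end{cases}
\end{equation}

Let $\omega$ be the form of weight $M\le N$ given by Proposition~\ref{prop:form}, and let $\omega'=\Theta^{N\,k!}\omega$. Note that $\ell-skN\,k!=1$ and $Me_w\le N\,k!$. Adding $N\,k!$ times \eqref{eq:theta} to \eqref{eq:form}, we get
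\[
\kappa_w(\omega')\ge\sum_\nu|w(t_\nu)|+\sum_\nu w^-(x_\nu)+
\begin{cases}Me_w&\text{if $w$ does not lie over $D$,}\\0&\text{if $w$ lies over $D$.}\end{cases}
\]
By Lemma~\ref{lemma:logorder}(2), the last term is the value of $\kappa_w$ on a local generator of $\rho^*M(K_Z+D)$. Since $Z'$ is normal, $\omega'$ and all the forms $t_\nu\omega'$ and $x_\nu\omega'$ are global sections of this line bundle. By (H4) they define a generically finite rational map. So $\rho^*(K_Z+D)$ is big, and as $\rho$ is finite, $K_Z+D$ is big.
\end{proof}

\begin{thm}\label{thm:tori}
Assume Conjecture~\ref{conj:LV} over $\Q$. Let $V\subset\Gm^s$ be a closed subvariety and $k\ge1$. There exists $n_0$ such that, for $x=(x_1,\dots,x_s)\in\Gm^s(\Qb)$ of degree at most $k$, the following hold.
\begin{enumerate}
\item If all $n_i\ge n_0$ and $(x_1^{n_1},\dots,x_s^{n_s})\in V$, then this point is torsion or lies on a positive dimensional coset contained in $V$.
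\item If $n\ge n_0$ and $x^n\in V$, then $x^n$ lies on a torsion coset contained in $V$.
\end{enumerate}
\end{thm}
\begin{proof}
Non-zero numbers of degree at most $k$, other than roots of unity, have height bounded away from zero. So a point that belongs to $\Gm^s(k,n)$ for every $n$ is torsion.

(1) Let $R_n$ be the set of points of $V(k,n)$ lying on no positive dimensional coset contained in $V$. The closures of the $R_n$ decrease, so they equal a fixed closed set for $n\ge n_0$. Let $U$ be one of its components. Then $R_n\cap U$ is dense in $U$ for every $n$. The stabilizer of $U$ is finite, as otherwise $U$ would be a union of positive dimensional cosets. By Theorem~\ref{thm:construction} and Conjecture~\ref{conj:LV}, $U$ is a point. It is torsion by the first paragraph.

(2) Let now $R_n$ be the set of points $x^{n'}\in V$ with $n'\ge n$ and $x$ of degree at most $k$, and define $n_0$ and $U$ in the same way. Let $H$ be the identity component of the stabilizer of $U$. The quotient $\Gm^s\to\Gm^s/H\simeq\Gm^{s'}$ is given by monomials, so it sends $x^{n'}$ to the $n'$-th power of a point of degree at most $k$. The variety $U/H$ has finite stabilizer. As before, it is a torsion point. So $U$ is a torsion coset.
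\end{proof}

\subsection{The case of curves with multiplicities}
Finite multiplicities need some care, because divisibility of intersection numbers is not preserved by blowing up. We will choose $g$ so that no blow-up takes place over the orbifold points.

\begin{thm}\label{thm:curves}
Assume Conjecture~\ref{conj:orb}. Let $(Y,\Delta)$ be a pair of dimension one over a number field $K$, with finite multiplicities. Let $f\in K(Y)$ be non-constant, and let $D_Y$ be the reduced divisor of its zeros and poles. Suppose that $D_Y$ and $\Delta$ are disjoint and that
\[
\deg(K_Y+D_Y+\Delta)>0.
\]
Let $R$ be a $\Delta$-integral set. Then there exists $n_0$ with the following property: if $P\in R$ and $f(P)=x^n$, with $x\in K^\times$ and $n\ge n_0$, then $x$ is a root of unity. When $\Delta=0$, Conjecture~\ref{conj:LV} for surfaces is enough.
\end{thm}
\begin{proof}
Suppose that there is a sequence of counterexamples $(P,x,n)$ with $n\to\infty$. Then $h(f(P))\to\infty$, so we may assume that the points $P$ are distinct. Enlarging $K$, assume that the points of $D_Y$ and $\Delta$ are rational. Choose a prime $p$ so large that:
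\begin{itemize}
\item $p$ does not divide the order of any zero or pole of $f$;
\item the divisor $\Delta'=\Delta+(1-\frac1p)D_Y$ satisfies $\deg(K_Y+\Delta')>0$;
\item $f(Q)$ is not a primitive $p$-th root of unity for any point $Q$ of $\Delta$.
\end{itemize}
By the first condition, the points $P$ with $p\mid n$ form a $\Delta'$-integral set. So do the points $P$ with a given value of $x$. These sets are finite by Theorem~\ref{thm:DG}. We may thus assume that the $x$ are distinct, and that $n$ lies in a fixed non-zero class modulo $p$. Adjoin to $K$ a primitive $p$-th root of unity $\zeta$, and set
\[
\xi=\zeta^n,\qquad g=T-\zeta,\qquad\tilde g=T-\xi.
\]
These do not depend on the term of the sequence, and \eqref{eq:divides} holds. The open set $U=Y\setminus(D_Y\cup f^{-1}(\xi))$ contains the support of $\Delta$.

For $m$ large and divisible there is a non-zero section $\eta$ of $m(K_Y+D_Y+\Delta)-2f^*([0]+[\infty])$. Let $N=m+1$, and assume that $n=a+Nq$ with $q\geq0$ and $a\in[N,2N)$ fixed. By Lemma~\ref{lemma:independent}, $(P,x)$ is generic in $Y\times\PP^1$. We may then assume that $(P,x,X)$ is generic in a geometric component of the surface $X^N=f/x^a$. This component is defined over $K$, since its $K$-points are dense. Let $Z_1$ be the normalization of $Y\times\PP^1$ in its function field.

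\'Etale locally on $U$ the function $f$ has an $N$-th root. There $Z_1$ is the product of the base with a smooth projective curve, made of components of $X^N=x^{-a}$. Consequently, over $U$ the map $Z_1\to Y$ is smooth, and the functions $x$, $X$ and $\Phi=(f-\xi)/(x-\zeta)$ are morphisms to $\PP^1$. Also, over $U$ the reduced preimage of $W$ is the curve $x\in\{0,\infty,\zeta\}$, which is \'etale over $U$. So there is a resolution $Z\to Z_1$, which is an isomorphism over $U$, such that $(x,X,\Phi)$ is a morphism on $Z$ and the reduced preimage $D$ of $W$ is a divisor with simple normal crossings.

Let $\pi:Z\to Y$ be the projection, and $\Delta_Z=D+\pi^*\Delta$. The fibers over the points of $\Delta$ are smooth and transversal to $D$. In particular they are reduced, with disjoint components. Hence $(Z,\Delta_Z)$ is a pair. By Lemma~\ref{lemma:avoid} and the hypothesis on $R$, almost all terms of our sequence lift to a dense $\Delta_Z$-integral set.

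Apply Proposition~\ref{prop:form} with the single function $t=f$, with $\ell=1$, and with $Y^\circ$ the complement of $\Delta$. It produces the form
\[
\omega=\omega_0\cdot\frac{\dlog f\wedge\dlog x}{x-\zeta}
\]
of weight $N$, where $\omega_0$ is built from $\eta$ and $\dlog x$. By \eqref{eq:form}, the forms $\omega$, $f\omega$ and $x\omega$ are sections of $N(K_Z+D)$ over $\pi^{-1}(Y^\circ)$. Along a component of $\pi^*\Delta$ the functions $f$, $x$ and $x-\zeta$ are units, so the only pole comes from $\eta$, and it is bounded by $m\,\pi^*\Delta$. The three forms are therefore global sections of
\[
N(K_Z+D)+m\,\pi^*\Delta\le N(K_Z+\Delta_Z).
\]
As $f$ and $x$ are algebraically independent, $K_Z+\Delta_Z$ is big. This contradicts Conjecture~\ref{conj:orb}, and it contradicts Conjecture~\ref{conj:LV} if $\Delta=0$.
\end{proof}

\section{Solutions of equation $a_1x_1^{n_1}+\dots+a_sx_s^{n_s}=1$}\label{sec:diagonal}

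In this section we assume Conjecture~\ref{conj:LV} over $\Q$.

\begin{thm}\label{thm:diagonal}
Let $a_1,\dots,a_s\in\Qb^\times$ and $k\ge1$. There exists $n_0$ with the following property. Suppose that $x_1,\dots,x_s$ lie in a number field of degree at most $k$, that all $n_i\ge n_0$, and that
\[
a_1x_1^{n_1}+\dots+a_sx_s^{n_s}=1,
\]
with no vanishing non-empty subsum. Then all the $x_i$ are roots of unity.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:tori}(1) to $V:\sum_ia_it_i=1$. A positive dimensional coset through $(t_i)$ contains a curve $u\mapsto(t_iu^{e_i})$ with some $e_j\neq0$. If this curve lies in $V$, the coefficient of $u^{e_j}$ in $\sum_ia_it_iu^{e_i}$ is a vanishing subsum.
\end{proof}

\subsubsection*{The equation $x^n+y^n=z^n$}

\begin{coro}\label{coro:flt}
For every $k$ there exists $n_0(k)$ with the following property. Let $L$ be a number field of degree at most $k$, let $n\ge n_0(k)$, and let $x,y,z\in L^\times$ satisfy $x^n+y^n=z^n$. Then $x/z$ and $y/z$ are roots of unity, and $\sqrt{-3}\in L$.
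\end{coro}
\begin{proof}
The first claim is Theorem~\ref{thm:diagonal}. Two roots of unity with sum $1$ are primitive sixth roots of unity.
\end{proof}

\subsubsection*{Equal sums of like powers}

\begin{coro}
For every $s$, if $n$ is large enough and positive integers satisfy $x_1^n+\dots+x_s^n=y_1^n+\dots+y_s^n$, then the $y_i$ are a permutation of the $x_i$.
\end{coro}
\begin{proof}
Split $\sum x_i^n-\sum y_i^n$ into minimal vanishing subsums, and divide each one by one of its terms. By Theorem~\ref{thm:diagonal} all terms of a subsum have the same absolute value. So each subsum has the form $x_i^n-y_j^n$.
\end{proof}

\subsubsection*{The equation $Ax^n+By^n=Cz^n$}
Here the bound on $n$ can be made independent of the coefficients. We eliminate them using three solutions, as Bombieri and Mueller did over function fields (\cite{BM}).

\begin{thm}\label{thm:two}
For every $k$ there exists $n_0(k)$ with the following property. Let $L$ be a number field of degree at most $k$, let $A,B,C\in L^\times$ and $n\ge n_0(k)$. Then the solutions $x,y,z\in L^\times$ of $Ax^n+By^n=Cz^n$ give at most two points $(x^n:y^n:z^n)$.
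\end{thm}
\begin{proof}
Suppose that they give three. Dividing by the coordinates of the first one, we get distinct points $(1,1)$, $(t_1,u_1)$, $(t_2,u_2)$, whose coordinates are $n$-th powers in $L^\times$, on a line $\alpha t+\beta u=\gamma$ with $\alpha\beta\gamma\ne0$. Hence $(t_1,u_1,t_2,u_2)$ lies on the fixed hypersurface
\[
V:(t_1-1)(u_2-1)=(t_2-1)(u_1-1)
\]
of $\Gm^4$, and in its open subset $V^\circ$ where $1,t_1,t_2$ are distinct and $u_1\notin\{1,t_1\}$. By Theorem~\ref{thm:tori}(2) it lies on a torsion coset contained in $V$. Torsion points are dense in that coset, so $V^\circ$ contains a torsion point.

This torsion point gives three collinear points whose coordinates have absolute value one. By the definition of $V^\circ$, their first coordinates are distinct and their line $\alpha't+\beta'u=\gamma'$ has $\alpha'\beta'\gamma'\neq0$. But the circles $|t|=1$ and $|\gamma'-\alpha't|=|\beta'|$ have different centers, so they meet in at most two points.
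\end{proof}

The number two is optimal, since any two points lie on a line.

\subsubsection*{The equation $Ax^m-By^n=C$}

\begin{thm}\label{thm:pillai}
Let $A,B,C$ be non-zero integers. The equation $Ax^m-By^n=C$ has finitely many solutions in integers $x,y,m,n\ge2$ with $(m,n)\ne(2,2)$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:diagonal}, $\min\{m,n\}$ is bounded, so by symmetry we may fix $m$. The theorem of Schinzel and Tijdeman (\cite{ST}) states that if a rational polynomial has at least two distinct roots, then its values at integers are of the form $y^n$, with $y\in\Z$ and $|y|>1$, only for bounded $n$. Applying it to $(Ax^m-C)/B$ bounds $n$. For fixed $(m,n)\neq(2,2)$ the curve has positive genus, and Siegel's theorem concludes the proof.
\end{proof}

\begin{remark}
In the last proof $k=1$, $s=2$ and $V$ is a line. By the bound in Theorem~\ref{thm:construction}, Pillai's conjecture follows from Conjecture~\ref{conj:LV} in dimension at most three.
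\end{remark}

\section{Solutions of generalized Fermat equations with a fixed exponent}\label{sec:fermat}

In this section we assume Conjecture~\ref{conj:orb}.

\subsubsection*{The equation $Ax^n+By^n=Cz^r$}

\begin{thm}\label{thm:nnr}
Let $A,B,C$ be non-zero integers and $r\ge2$. If $n$ is large enough, every non-trivial primitive solution of $Ax^n+By^n=Cz^r$ has $|x|=|y|=1$. In particular, $x^n+y^n=z^r$ has no non-trivial primitive solutions for $n$ large enough.
\end{thm}
\begin{proof}
Take $Y=\PP^1$ with its coordinate $f$, and $\Delta=(1-\frac1r)[-B/A]$. Then $\deg(K_Y+D_Y+\Delta)=1-\frac1r>0$. In a primitive solution $\gcd(x,y)$ is prime to $z$, so its $n$-th power divides $C$. Hence $x$ and $y$ are coprime once $n$ is large. For $v\nmid ABC$, the point $P=(x/y)^n$ then satisfies
\[
\lambda_v([-B/A],P)=v(Ax^n+By^n)=r\,v(z).
\]
So these points form a $\Delta$-integral set, and Theorem~\ref{thm:curves} gives $x/y=\pm1$ for large $n$. The last claim holds because $\pm2$ is not an $r$-th power.
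\end{proof}

\subsubsection*{The equation $F(x^a,y^b)=Cz^n$}

\begin{thm}\label{thm:forms}
Let $F$ be an integral binary form of degree $e\ge2$, with non-zero discriminant and $F(1,0)F(0,1)\ne0$. Suppose that $F$ is reducible over some imaginary quadratic field $K$. Let $C\ne0$ and $a,b\ge1$ be integers with $\frac1a+\frac1b<e$. If $n$ is large enough, every non-trivial primitive solution of
\[
F(x^a,y^b)=Cz^n
\]
has $|z|=1$. If $e\ge3$, Conjecture~\ref{conj:LV} for surfaces is enough.
\end{thm}
\begin{proof}
Put $\alpha=x^a$, $\beta=y^b$ and $P=(\alpha:\beta)\in Y=\PP^1$. The integer $\gcd(\alpha,\beta)$ is prime to $z$, so it divides $C$. Therefore the points $P$ form a $\Delta$-integral set for
\[
\Delta=\left(1-\tfrac1a\right)[(0:1)]+\left(1-\tfrac1b\right)[(1:0)].
\]
If $e\ge3$, take instead $\Delta=0$.

Write $F=GH$ over $K$, with $G$ and $H$ coprime of positive degree, and let $f_0=G^{\deg H}/H^{\deg G}$. The divisor $D_Y$ of zeros and poles of $f_0$ consists of the $e$ roots of $F$. It is disjoint from $\Delta$, and $\deg(K_Y+D_Y+\Delta)>0$ in both cases.

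Let $v$ be a finite place of $K$. The resultant of $G$ and $H$ is non-zero and $\gcd(\alpha,\beta)\mid C$. So the minimum of $v(G(\alpha,\beta))$ and $v(H(\alpha,\beta))$ is bounded in absolute value by a constant $c_v$, which does not depend on the solution and vanishes for almost all $v$. The sum of the two valuations is $v(C)+n\,v(z)$. Hence each of them differs from a multiple of $n$ by at most $c_v+v(C)$. It follows that
\[
(f_0(P))=\mathfrak b\,\mathfrak a^n
\]
for fractional ideals $\mathfrak a,\mathfrak b$, with $\mathfrak b$ in a finite set independent of $n$ and of the solution.

Let $h_K$ be the class number of $K$. Since $K$ has finitely many units,
\[
f_0(P)^{h_K}=c\,\gamma^n,
\]
with $\gamma\in K^\times$ and $c$ in a fixed finite set. Apply Theorem~\ref{thm:curves} to each of the functions $f=f_0^{h_K}/c$. For $n$ large, $\gamma$ is a root of unity of $K$, so $P$ belongs to a fixed finite set. As $\gcd(\alpha,\beta)\mid C$, so does $(\alpha,\beta)$. Then $|z|^n$ is bounded, which forces $|z|=1$ for large $n$.
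\end{proof}

\subsubsection*{The equations $x^4+dy^2=z^n$ and $x^2+dy^6=z^n$}

\begin{coro}\label{coro:alld}
For every integer $d>0$ there exists $n_0(d)$ such that, for $n\ge n_0(d)$, neither of the equations
\[
x^4+dy^2=z^n,\qquad x^2+dy^6=z^n
\]
has a non-trivial primitive solution.
\end{coro}
\begin{proof}
Apply Theorem~\ref{thm:forms} to $F(\alpha,\beta)=\alpha^2+d\beta^2$ and $K=\Q(\sqrt{-d})$, with $(a,b)=(2,1)$ and $(a,b)=(1,3)$. A non-trivial solution has $z^n\ge1+d>1$.
\end{proof}

\subsubsection*{The equation $x^q\pm y^r=z^n$}

\begin{coro}
Let $q,r\ge2$ have a common factor, with $(q,r)\ne(2,2)$. If $n$ is large enough, every non-trivial primitive solution of $x^q\pm y^r=z^n$ has $|z|=1$. If $\gcd(q,r)\ge3$, as in the equation $x^r+y^r=z^n$, Conjecture~\ref{conj:LV} for surfaces is enough.
\end{coro}
\begin{proof}
Let $e=\gcd(q,r)$. The form $\alpha^e\pm\beta^e$ is reducible over $\Q(\sqrt{-1})$. Apply Theorem~\ref{thm:forms} with $a=q/e$ and $b=r/e$.
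\end{proof}

\begin{remark}
The method needs a function whose value at the solution is a perfect power, up to finitely many constants. For non-square $-d>0$, the units of the real field $\Q(\sqrt{-d})$ prevent this in \eqref{eq:24n} and \eqref{eq:26n}. We also know no such function when the exponents of \eqref{eq:gfe} are pairwise coprime. We do not know whether Conjectures~\ref{conj:LV} and~\ref{conj:orb} imply the full Fermat--Catalan conjecture.
\end{remark}

\begin{thebibliography}{CHM97}

\bibitem[Abr94]{Abr94} D.~Abramovich. Subvarieties of semiabelian varieties. \emph{Compositio Math.} 90 (1994).

\bibitem[Abr97]{Abr97} D.~Abramovich. Uniformity of stably integral points on elliptic curves. \emph{Invent. Math.} 127 (1997).

\bibitem[BC12]{BC} M.~A. Bennett and I.~Chen. Multi-Frey $\Q$-curves and the Diophantine equation $a^2+b^6=c^n$. \emph{Algebra Number Theory} 6 (2012).

\bibitem[BM91]{BM} E.~Bombieri and J.~Mueller. The generalized Fermat equation in function fields. \emph{J. Number Theory} 39 (1991).

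\bibitem[BMV26]{BMV} J.~S. Balakrishnan, J.~S. M\"uller and J.~Vonk. Local heights on non-split Cartan modular curves. arXiv:2612.35425.

\bibitem[Cam11]{Cam} F.~Campana. Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes. \emph{J. Inst. Math. Jussieu} 10 (2011).

\bibitem[CHM97]{CHM} L.~Caporaso, J.~Harris and B.~Mazur. Uniformity of rational points. \emph{J. Amer. Math. Soc.} 10 (1997).

\bibitem[CPV26]{CPV} P.-J. Cazorla Garc\'ia, A.~Pacetti and L.~Villagra Torcomian. Trivial solutions in generalized Fermat equations. arXiv:2611.10667.

\bibitem[CZ10]{CZ} P.~Corvaja and U.~Zannier. Integral points, divisibility between values of polynomials and entire curves on surfaces. \emph{Adv. Math.} 225 (2010).

\bibitem[Dar97]{Dar97} H.~Darmon. Faltings plus epsilon, Wiles plus epsilon, and the generalized Fermat equation. \emph{C. R. Math. Rep. Acad. Sci. Canada} 19 (1997).

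\bibitem[Dar00]{Dar00} H.~Darmon. Rigid local systems, Hilbert modular forms, and Fermat's last theorem. \emph{Duke Math. J.} 102 (2000).

\bibitem[DG95]{DG} H.~Darmon and A.~Granville. On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$. \emph{Bull. London Math. Soc.} 27 (1995).

\bibitem[DJ09]{DJ} L.~Dieulefait and J.~Jim\'enez Urroz. Solving Fermat-type equations via modular $\Q$-curves over polyquadratic fields. \emph{J. Reine Angew. Math.} 633 (2009).

\bibitem[Ell04]{Ell} J.~S. Ellenberg. Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$. \emph{Amer. J. Math.} 126 (2004).

\bibitem[GPV]{GPV} F.~Golfieri Madriaga, A.~Pacetti and L.~Villagra Torcomian. On endomorphism algebras of $\mathrm{GL}_2$-type abelian varieties and Diophantine applications.

\bibitem[HS00]{HS} M.~Hindry and J.~H. Silverman. \emph{Diophantine geometry: an introduction}. Graduate Texts in Mathematics 201, Springer, 2000.

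\bibitem[Iit76]{Iit} S.~Iitaka. Logarithmic forms of algebraic varieties. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 23 (1976).

\bibitem[Kou20]{Kou} A.~Koutsianas. On the generalized Fermat equation $a^2+3b^6=c^n$. \emph{Bull. Hellenic Math. Soc.} 64 (2020).

\bibitem[Pac97]{Pac} P.~L. Pacelli. Uniform boundedness for rational points. \emph{Duke Math. J.} 88 (1997).

\bibitem[PV22]{PV} A.~Pacetti and L.~Villagra Torcomian. $\Q$-curves, Hecke characters and some Diophantine equations. \emph{Math. Comp.} 91 (2022).

\bibitem[Sil05]{Sil} J.~H. Silverman. Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups. \emph{Monatsh. Math.} 145 (2005).

\bibitem[ST76]{ST} A.~Schinzel and R.~Tijdeman. On the equation $y^m=P(x)$. \emph{Acta Arith.} 31 (1976).

\bibitem[Tur26]{Tur} G.~C. Turcas. On Serre's uniformity question and the Bombieri--Lang conjecture. arXiv:2612.13015.

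\bibitem[Voj00]{Voj} P.~Vojta. On the $ABC$ conjecture and Diophantine approximation by rational points. \emph{Amer. J. Math.} 122 (2000).

\bibitem[Wal09]{Wal} M.~Waldschmidt. Perfect powers: Pillai's works and their developments. arXiv:0908.4031.

\end{thebibliography}
\end{document}
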